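\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\EE}{E}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\NN}{\mathbb{N}}

\title[Gorenstein projective modules and a conjecture of Gruson]{On Gorenstein flatness of Gorenstein projective modules and a conjecture of Gruson}
\author{Claude}
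\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question whether Gorenstein projective modules are Gorenstein flat, in two directions.
\begin{enumerate}
\item They are over every commutative noetherian ring, of any Krull dimension.
\item Over the coherent ring $k[x_1,x_2,\dots][u,v]/(u,v)^2$, they are if and only if the field $k$ has fewer than $\aleph_\omega$ elements.
\end{enumerate}
The second result rests on a proof of Gruson's conjecture on the modules $\Ext^j_B(K,B)$, where $B$ is a polynomial ring and $K$ is its fraction field.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a ring. Gorenstein projective and Gorenstein flat $R$-modules were introduced in \cite{EJ,EJT}; their definitions are recalled in Section \ref{sec:prelim}. Projective modules are flat, and it is a long-standing question whether Gorenstein projective modules are Gorenstein flat; see \cite{Holm,CFH,SS}. The argument of \cite[Proposition 3.4]{Holm} gives a positive answer when $R$ is right coherent and flat left $R$-modules have finite projective dimension. By \cite{RG}, this covers commutative noetherian rings of finite Krull dimension. The same restriction on the dimension occurs in two related results: Gorenstein projectivity localizes \cite{CFH}, and Gorenstein projective precovers exist \cite{Jor,MS}. Over arbitrary rings, precovers were obtained in \cite{CS} from a large cardinal hypothesis.

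Flat modules of large projective dimension are therefore the obstacle, and the basic example is the fraction field $K$ of $B=k[x_1,\dots,x_n]$. Write $|B|=\aleph_c$. Osofsky \cite{Os} proved that $K$ has projective dimension $\min\{n,c+1\}$. Gruson conjectured that this is the one and only degree $j$ in which $\Ext^j_B(K,B)$ is nonzero. This was known when $\min\{n,c+1\}\le 2$; see \cite{Gr} and \cite{Na}, where the conjecture is recorded. We settle the Gorenstein question, negatively in general and positively for commutative noetherian rings, and we prove Gruson's conjecture along the way.

\begin{theorem}[Theorems \ref{thm:coherent} and \ref{thm:noetherian}]\label{thm:intro1}\leavevmode
\begin{enumerate}
\item Over a module-finite algebra over a commutative noetherian ring, every Gorenstein projective module is Gorenstein flat.
\item Let $k$ be a field and $R=k[x_1,x_2,\dots][u,v]/(u,v)^2$, a commutative coherent ring. Every Gorenstein projective $R$-module is Gorenstein flat if and only if $|k|<\aleph_\omega$.
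\end{enumerate}
\end{theorem}

\begin{theorem}[Theorem \ref{thm:gruson}]\label{thm:intro2}
Let $B=k[x_1,\dots,x_n]$ with $n\ge1$, let $K$ be its fraction field, and write $|B|=\aleph_c$. For every nonzero free $B$-module $F$,
\[\Ext^j_B(K,F)\ne0\iff j=\min\{n,c+1\}.\]
\end{theorem}

It follows from Theorem \ref{thm:intro1}(1) that, over every commutative noetherian ring, Gorenstein projectivity localizes and Gorenstein projective precovers exist (Corollary \ref{cor:consequences}). All proofs are in ZFC. We recall an announcement, which we have not been able to verify, of a coherent counterexample under a large cardinal hypothesis; other recent preprints may also bear on the existence of a counterexample.

The method is adapted from Zhang's computation of the injective dimension of $F$-finite $F$-modules and holonomic $D$-modules \cite{Zh}. There, the cohomology at the last spot of an injective resolution is divisible, and a finiteness property rules this out because there are too many closed points. Inverting the polynomials in one variable then drives an induction that gains one homological degree at each step. In Section \ref{sec:gruson} we run this argument at the \emph{first} nonvanishing spot, with a bound on cardinality in place of finite length. In Section \ref{sec:noetherian} we pass, as in \cite[Section 3]{Zh}, between $\EE(R/\fp)$ and the closed points along a resolution whose last term is supported at a maximal ideal.

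\section{Preparatory results on Gorenstein modules and injective resolutions}\label{sec:prelim}

This section fixes notation, states the results we quote, and proves two lemmas. Modules are left modules unless we say otherwise. Complexes are indexed cohomologically. Tensor products of complexes are totalized with direct sums, and Hom complexes with products.

\subsection{Gorenstein projective and Gorenstein flat modules} Let $\Lambda$ be a ring.

\begin{definition}[\cite{EJ,EJT}]
An acyclic complex $P$ of projective $\Lambda$-modules is \emph{totally acyclic} if $\Hom_\Lambda(P,F)$ is acyclic for every free module $F$. A module is \emph{Gorenstein projective} if it is $\coker(P^{-1}\to P^0)$ for such a complex.

A module is \emph{Gorenstein flat} if it is $\coker(P^{-1}\to P^0)$ for an acyclic complex $P$ of flat modules such that $J\otimes_\Lambda P$ is acyclic for every injective right module $J$.
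\end{definition}

If $P$ is an acyclic complex of flat modules and $G=\coker(P^{-1}\to P^0)$, then
\begin{equation}\label{eq:tor}
\Tor_i^\Lambda(J,G)=\HH^{-i}(J\otimes_\Lambda P)\qquad(i\ge1).
\end{equation}
Thus $\Tor_i^\Lambda(J,G)=0$ for $i\geq1$ when $G$ is Gorenstein flat and $J$ is injective. By dimension shifting, the same holds for $i\gg0$ when $G$ has a finite resolution by Gorenstein flat modules.

\begin{remark}\label{rem:facts}
We will use the following known results.
\begin{enumerate}
\item If $|\Lambda|\le\aleph_c$ with $c$ finite, then flat $\Lambda$-modules have projective dimension at most $c+1$ \cite{GJ}.
\item If $R$ is commutative and coherent and $J$ is an injective $R$-module, then $\Hom_{\mathbb Z}(J,\mathbb Q/\mathbb Z)$ is flat \cite{ChS}.
\item Let $\mathcal{PGF}$ be the class of modules $\coker(P^{-1}\to P^0)$, where $P$ is an acyclic complex of \emph{projective} modules and $J\otimes_\Lambda P$ is acyclic for all injective right modules $J$. These modules are Gorenstein projective, and $(\mathcal{PGF},\mathcal{PGF}^\perp)$ is a complete cotorsion pair \cite[Section 4]{SS}.
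\item If $K$ is the fraction field of $B=k[x_1,\dots,x_n]$, then $\Ext^j_B(K,B)\neq0$ for some $j$. This is part of the theorem of \cite{Na} that affine algebras have full cosupport.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:bounded}
Let $P$ be a complex of projective $\Lambda$-modules. Call a bounded complex $N$ \emph{$P$-acyclic} if $\Hom_\Lambda(P,N)$ is acyclic.
\begin{enumerate}
\item If two terms of a short exact sequence of bounded complexes are $P$-acyclic, so is the third.
\item A bounded complex of $P$-acyclic modules is $P$-acyclic.
\item If two bounded complexes are isomorphic in the derived category and one is $P$-acyclic, so is the other.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\Hom_\Lambda(P,-)$ preserves short exact sequences of complexes. This gives (1), and (2) follows by induction on the length. A bounded acyclic complex has a finite filtration whose factors are contractible complexes $0\to M\xrightarrow{=}M\to0$, so it is $P$-acyclic. Passing to cones, we see that $\Hom_\Lambda(P,-)$ preserves quasi-isomorphisms of bounded complexes. An isomorphism as in (3) is a zigzag of such quasi-isomorphisms.
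\end{proof}

\subsection{Injective resolutions} The next lemma describes the first nonvanishing $\Ext$ module of a fraction field after a change of rings.

\begin{lemma}\label{lem:firstspot}
Let $C\subseteq C'$ be a flat extension of commutative domains with fraction fields $L\subseteq L'$, and let $F$ be a $C'$-module. Assume that $\Ext^j_C(L,F)=0$ for $j<r$. Then $\Ext^j_{C'}(L',F)=0$ for $j<r$, and
\[\Ext^r_{C'}(L',F)\cong\Hom_{C'}\bigl(L',\Ext^r_C(L,F)\bigr).\]
\end{lemma}

\begin{proof}
Let $I$ be an injective resolution of $F$ over $C'$. By flatness it is also an injective resolution over $C$. Hence $X=\Hom_C(L,I)$ has cohomology $\Ext^*_C(L,F)$. Its terms are injective $C'$-modules because $L$ is flat over $C$. Since $L'\otimes_CL=L'$, we have $\Hom_{C'}(L',X)\cong\Hom_{C'}(L',I)$.

The complex $X$ is bounded below and exact in degrees less than $r$. It is therefore homotopy equivalent to a complex that starts in degree $r$. Both assertions now follow from the left exactness of $\Hom_{C'}(L',-)$.
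\end{proof}

\begin{remark}\label{rem:dualizing}
Let $(S,\fn)$ be a complete noetherian local ring and set $E=\EE_S(S/\fn)$. Then $S$ has a dualizing complex $D$ with
\[D^{-i}=\bigoplus_{\dim S/\fP=i}\EE_S(S/\fP).\]
Local duality gives an isomorphism $\mathbf R\Gamma_\fn(S)\cong\Hom_S(D,E)$ in the derived category of $S$ \cite[Chapter V]{Ha}. The right side is a bounded complex of flat $S$-modules, since $\Hom$ of two injective modules over a commutative noetherian ring is flat.
\end{remark}

\section{Extensions of the fraction field of a polynomial ring}\label{sec:gruson}

Throughout this section $A$ is a polynomial ring over a field $k$ in finitely or countably many variables $x_1,x_2,\dots$, and $K$ is its fraction field. We first show that a class in the $\Ext$ module of a small module cannot be divisible along too many hyperplanes. The use of cardinality resembles the proof that separately polynomial functions over an uncountable field are polynomial \cite{Pa}.

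\begin{proposition}\label{prop:divisible}
Let $x_i$ be one of the variables, let $\ell\subseteq k$ be an infinite subfield, and set $C=\ell[x_1,\dots,x_{i-1}]$. Let $M$ be a $C$-module with $|M|\le|\ell|$, and let $F$ be a free $A$-module. If $\xi$ is a nonzero element of the $A$-module $\Ext^j_C(M,F)$, then
\[\bigl|\{t\in k\mid \xi\in(x_i-t)\Ext^j_C(M,F)\}\bigr|\le|\ell|.\]
\end{proposition}

\begin{proof}
Choose a free resolution $G_\bullet$ of $M$ over $C$ whose terms have cardinality at most $|\ell|$. Represent $\xi$ by a cocycle $\varphi\colon G_j\to F$. Fix an $A$-basis of $F$, and let $\mathcal B$ be the $k$-basis of $F$ consisting of the products of its members with the monomials.

Let $\ell'$ be the field generated over $\ell$ by the $\mathcal B$-coordinates of all elements of $\varphi(G_j)$. Then $|\ell'|=|\ell|$. The $\ell'$-span $F'$ of $\mathcal B$ is a $C$-submodule of $F$ containing $\varphi(G_j)$. So $\xi$ is the image of a class $\xi'\in\Ext^j_C(M,F')$, and $\xi'\ne0$.

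\medskip
\noindent\emph{Claim.} If $t\in k$ is transcendental over $\ell'$, then the composition $F'\to F\to F/(x_i-t)F$ is a split monomorphism of $C$-modules.

\begin{proof}[Proof of Claim]
Let $N$ be the $\ell'$-span of the members of $\mathcal B$ whose monomial does not involve $x_i$. It is a module over $\ell'[x_1,\dots,x_{i-1}]$, and
\[F'=N\otimes_{\ell'}\ell'[x_i],\qquad F/(x_i-t)F=N\otimes_{\ell'}k.\]
The map in question is obtained by applying $N\otimes_{\ell'}-$ to the evaluation map $\ell'[x_i]\to k$, $x_i\mapsto t$. That map is injective, so it has an $\ell'$-linear retraction $\rho$. Then $N\otimes\rho$ is a $C$-linear retraction.
\end{proof}

Suppose that $\xi$ is divisible by $x_i-t$. Then $\xi$, and hence $\xi'$, maps to zero in $\Ext^j_C(M,F/(x_i-t)F)$. Since $\xi'\neq0$, the Claim shows that $t$ is algebraic over $\ell'$. At most $|\ell|$ elements of $k$ are algebraic over $\ell'$.
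\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $m\ge1$, and assume that $A$ has at least $m$ variables. If $m\ge2$, assume also that $|k|\ge\aleph_{m-1}$. Then $\Ext^j_A(K,F)=0$ for every free $A$-module $F$ and every $j<m$.
\end{theorem}

\begin{proof}
No nonzero element of $F$ is divisible by all powers of $x_1$. This settles the case $m=1$.

Let $m\ge2$. Choose subfields $k_1\subseteq\dots\subseteq k_m\subseteq k$ with $|k_i|=\aleph_{i-1}$, and set
\[B_i=k_i[x_1,\dots,x_i],\qquad K_i=k_i(x_1,\dots,x_i).\]
The extensions $B_1\subseteq\dots\subseteq B_m\subseteq A$ are flat. We show by induction on $i$ that
\begin{equation}\label{eq:induction}
\Ext^j_{B_i}(K_i,F)=0\quad\text{for } j<i.
\end{equation}
The case $i=1$ follows from the first sentence of the proof.

Let $i\ge2$ and set $H=\Ext^{i-1}_{B_{i-1}}(K_{i-1},F)$. The induction hypothesis and Lemma \ref{lem:firstspot} give \eqref{eq:induction} for $j<i-1$. They also give
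\[\Ext^{i-1}_{B_i}(K_i,F)\cong\Hom_{B_i}(K_i,H).\]
An element in the image of a $B_i$-linear map $K_i\to H$ is divisible in $H$ by $x_i-t$ for every $t\in k_i$. Now $|k_i|>|k_{i-1}|=|K_{i-1}|$. By Proposition \ref{prop:divisible}, applied with $\ell=k_{i-1}$ and $M=K_{i-1}$, such an element is zero. This proves \eqref{eq:induction}.

Finally, apply Lemma \ref{lem:firstspot} to $B_m\subseteq A$ with $r=m$.
\end{proof}

\begin{corollary}\label{cor:total}
If $A=k[x_1,x_2,\dots]$ has infinitely many variables and $|k|\ge\aleph_\omega$, then $\Ext^j_A(K,F)=0$ for every free $A$-module $F$ and every $j\geq0$.
\end{corollary}

\begin{proof}
Theorem \ref{thm:vanishing} applies for every $m$.
\end{proof}

\begin{theorem}[Gruson's conjecture]\label{thm:gruson}
Let $B=k[x_1,\dots,x_n]$ with $n\ge1$, let $K$ be its fraction field, and write $|B|=\aleph_c$. Set $m=\min\{n,c+1\}$. If $F$ is a nonzero free $B$-module, then $\Ext^j_B(K,F)\ne0$ if and only if $j=m$.
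\end{theorem}

\begin{proof}
If $m\ge2$, then $c\ge1$ and $|k|=\aleph_c\ge\aleph_{m-1}$. So Theorem \ref{thm:vanishing} gives the vanishing for $j<m$. The ring $B$ has global dimension $n$, and $K$ is flat. Together with Remark \ref{rem:facts}(1), this gives the vanishing for $j>m$. By Remark \ref{rem:facts}(4), the one remaining module $\Ext^m_B(K,B)$ is nonzero. It is a direct summand of $\Ext^m_B(K,F)$.
\end{proof}

\section{Gorenstein projective modules over coherent rings}\label{sec:coherent}

Corollary \ref{cor:total} provides a flat module that is invisible to all free modules. In this section we turn it into a totally acyclic complex.

Let $Q=k[u,v]/(u,v)^2$ with maximal ideal $\fn=(u,v)$. It is well known that $Q$ has acyclic complexes of free modules that are not totally acyclic; see \cite{IK}. We use the following explicit one. Choose an infinite-dimensional $k$-vector space $V$ and an isomorphism $(\alpha,\beta)\colon V\to V\oplus V$. Let $W$ be the complex with $W^i=Q\otimes_kV$ for all $i\in\mathbb Z$ and
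\[d(q\otimes w)=uq\otimes\alpha(w)+vq\otimes\beta(w).\]
The map $d$ kills $\fn\otimes V$ and sends $1\otimes V$ isomorphically onto $\fn\otimes V$. Hence $W$ is acyclic.

\begin{proposition}\label{prop:tensor}
Let $A$ be a commutative domain containing $k$, with fraction field $K$. Let $Y$ be a free resolution of $K$ over $A$. Set
\[R=Q\otimes_kA,\qquad P=W\otimes_kY,\qquad J=\Hom_k(Q,k)\otimes_kK.\]
\begin{enumerate}
\item $P$ is an acyclic complex of free $R$-modules.
\item If $F$ is an $A$-module with $\Ext^j_A(K,F)=0$ for all $j$, then $\Hom_R(P,Q\otimes_kF)$ is acyclic.
\item $J$ is an injective $R$-module, and $\HH^i(J\otimes_RP)\ne0$ for every $i\in\mathbb Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The terms of $P$ are direct sums of the free $R$-modules $W^a\otimes_kY^b$. The complex $W$ is contractible over $k$, so $P$ is as well.

(2) Adjunction and the finite dimensionality of $Q$ give
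\[\Hom_R(P,Q\otimes_kF)\cong\Hom_Q\bigl(W,\Hom_A(Y,Q\otimes_kF)\bigr)\cong\Hom_Q\bigl(W,Q\otimes_k\Hom_A(Y,F)\bigr).\]
By assumption $\Hom_A(Y,F)$ is acyclic, hence contractible over $k$. So $Q\otimes_k\Hom_A(Y,F)$ is contractible over $Q$, and the last complex in the display is contractible.

(3) The $A$-module $K$ is torsion-free and divisible, hence injective. Therefore $J\cong\Hom_A(R,K)$ is injective over $R$. Write $Q^*=\Hom_k(Q,k)$. Then
\[J\otimes_RP\cong(Q^*\otimes_QW)\otimes_k(K\otimes_AY).\]
The only cohomology of $K\otimes_AY$ is $K$, in degree $0$. By the K\"unneth formula,
\[\HH^i(J\otimes_RP)\cong\HH^i(Q^*\otimes_QW)\otimes_kK.\]
Let $1^*,u^*,v^*$ be the basis of $Q^*$ dual to $1,u,v$. Each term of $Q^*\otimes_QW$ is $Q^*\otimes_kV$, and
\[d(u^*\otimes w)=1^*\otimes\alpha(w),\qquad d(v^*\otimes w)=1^*\otimes\beta(w),\qquad d(1^*\otimes w)=0.\]
Since $(\alpha,\beta)$ is surjective, there is a nonzero $w\in\ker\alpha$. Then $u^*\otimes w$ is a cycle in every degree. It is not a boundary, because all boundaries lie in $1^*\otimes V$.
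\end{proof}

\begin{theorem}\label{thm:coherent}
Let $k$ be a field. The ring $R=k[x_1,x_2,\dots][u,v]/(u,v)^2$ is coherent, and the following hold.
\begin{enumerate}
\item If $|k|\ge\aleph_\omega$, there is a Gorenstein projective $R$-module that is not Gorenstein flat. It does not even have a finite resolution by Gorenstein flat modules.
\item If $|k|<\aleph_\omega$, every Gorenstein projective $R$-module is Gorenstein flat.
\end{enumerate}
\end{theorem}

\begin{proof}
A finitely generated ideal of $R$ is extended from one of the noetherian subrings $Q[x_1,\dots,x_n]$, over which $R$ is free. It is therefore finitely presented, and $R$ is coherent.

(1) Apply Proposition \ref{prop:tensor} with $A=k[x_1,x_2,\dots]$. Every free $R$-module has the form $Q\otimes_kF$ with $F$ free over $A$. By Corollary \ref{cor:total} and parts (1) and (2) of the proposition, $P$ is totally acyclic. So $G=\coker(P^{-1}\to P^0)$ is Gorenstein projective. By part (3) and \eqref{eq:tor}, the injective module $J$ satisfies
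\[\Tor^R_i(J,G)\neq0\quad\text{for all } i\ge1.\]
As noted after \eqref{eq:tor}, this proves the assertion.

(2) This is the argument of \cite{Holm}. Let $P$ be any totally acyclic complex and let $J$ be any injective module. By Remark \ref{rem:facts}(1) and (2), the module $J^+=\Hom_{\mathbb Z}(J,\mathbb Q/\mathbb Z)$ has finite projective dimension. By Lemma \ref{lem:bounded}, the complex
\[\Hom_R(P,J^+)\cong\Hom_{\mathbb Z}(J\otimes_RP,\mathbb Q/\mathbb Z)\]
is acyclic. Hence so is $J\otimes_RP$.
\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item The proof of (2) applies to every commutative coherent ring with fewer than $\aleph_\omega$ elements. Taking $|k|=\aleph_\omega$ thus gives a commutative coherent counterexample of the least possible cardinality.
\item For $k=\mathbb C$, the question for $R$ is independent of ZFC, since the inequality $2^{\aleph_0}<\aleph_\omega$ is.
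\item Gorenstein projectivity does not localize in this example. For $\fp=(u,v)$, the ring $R_\fp=Q\otimes_kK$ is artinian and $J$ is an injective $R_\fp$-module. Moreover $\Tor_i^{R_\fp}(J,G_\fp)=\Tor_i^R(J,G)\ne0$ for $i\geq1$. So $G_\fp$ is not Gorenstein flat, and by Theorem \ref{thm:noetherian} it is not Gorenstein projective.
\end{enumerate}
\end{remark}

\section{Gorenstein projective modules over noetherian rings}\label{sec:noetherian}

In this section $R$ is a commutative noetherian ring, $\Lambda$ is a module-finite $R$-algebra, and $P$ is a complex of projective $\Lambda$-modules. For an $R$-module, or a bounded complex of $R$-modules, $J$ we set
\[T(J)=\Hom_R(\Lambda,J)\otimes_\Lambda P,\]
where $\Hom_R(\Lambda,J)$ is a right $\Lambda$-module by $(ga)(\lambda)=g(a\lambda)$. Since $\Lambda$ is finitely presented over $R$, the functor $T$ commutes with direct sums and filtered colimits of modules. It also preserves degreewise split short exact sequences of bounded complexes.

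Testing total acyclicity with a dualizing complex goes back to \cite{Jor,IK}, and \cite{CK} removes the dualizing complex from a related characterization of Gorenstein rings. Our observation is that local cohomology at a \emph{maximal} ideal has finite projective dimension, whatever the dimension of $R$. Its Matlis dual is the dualizing complex of the completion, which involves the nonmaximal primes as well.

\begin{proposition}\label{prop:closed}
Assume that $\Hom_\Lambda(P,\Lambda^{(\NN)})$ is acyclic. Let $\fm$ be a maximal ideal of $R$, let $S$ be the completion of $R_\fm$, and let $D$ be as in Remark \ref{rem:dualizing}. Then $T(D)$ is acyclic.
\end{proposition}

\begin{proof}
For $f\in R$ there is an exact sequence
\[0\to\Lambda[z]\xrightarrow{\,1-fz\,}\Lambda[z]\to\Lambda_f\to0,\]
and $\Lambda[z]\cong\Lambda^{(\NN)}$. By Lemma \ref{lem:bounded}(1), each $\Lambda_f$ is $P$-acyclic. Let $\check C$ be the \v Cech complex of $R$ on a finite set of generators of $\fm$. By Lemma \ref{lem:bounded}(2), $\Lambda\otimes_R\check C$ is $P$-acyclic.

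The cohomology of $\check C$ is $\fm$-power torsion, so $\check C\to\check C\otimes_RS$ is a quasi-isomorphism. By Remark \ref{rem:dualizing}, $\check C$ is then isomorphic to $\Hom_S(D,E)$ in the derived category of $R$. Both are bounded complexes of flat $R$-modules. Applying $\Lambda\otimes^{\mathbf L}_R-$, we obtain in the derived category of $\Lambda$
\[\Lambda\otimes_R\check C\;\cong\;\Lambda\otimes_R\Hom_S(D,E)\;\cong\;\Hom_S\bigl(\Hom_R(\Lambda,D),E\bigr).\]
The second map sends $\lambda\otimes\varphi$ to $g\mapsto\varphi(g(\lambda))$. It is $\Lambda$-linear, and it is bijective because $\Lambda$ is finitely presented over $R$ and $E$ is injective over $S$.

By Lemma \ref{lem:bounded}(3) and adjunction, the complex
\[\Hom_\Lambda\bigl(P,\Hom_S(\Hom_R(\Lambda,D),E)\bigr)\cong\Hom_S(T(D),E)\]
is acyclic. Since $E$ is an injective cogenerator over $S$, so is $T(D)$.
\end{proof}

\begin{proposition}\label{prop:allprimes}
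Assume that $\Hom_\Lambda(P,\Lambda^{(\NN)})$ is acyclic. Then $T(\EE_R(R/\fp))$ is acyclic for every prime ideal $\fp$ of $R$.
\end{proposition}

\begin{proof}
Choose a maximal ideal $\fm\supseteq\fp$, and let $S$ and $D$ be as in Proposition \ref{prop:closed}.

\medskip
\noindent\emph{Claim.} $T(\EE_S(S/\fP))$ is acyclic for every prime ideal $\fP$ of $S$.

\begin{proof}[Proof of Claim]
We use induction on the height of $\fP$. The complex $T(D_\fP)\cong T(D)_\fP$ is acyclic by Proposition \ref{prop:closed}. The last nonzero term of $D_\fP$ is $\EE_S(S/\fP)$. Every earlier term is a direct sum of modules $\EE_S(S/\fQ)$ with $\fQ\subsetneq\fP$.

Let $D'$ be the quotient of $D_\fP$ by its last term. By the induction hypothesis, $T$ sends each of the finitely many terms of $D'$ to an acyclic complex. So $T(D')$ is acyclic. The Claim follows from the degreewise split exact sequence
\[0\to\EE_S(S/\fP)[\dim S/\fP]\to D_\fP\to D'\to0.\qedhere\]
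\end{proof}

As $S$ is faithfully flat over $R_\fm$, some prime $\fP$ of $S$ lies over $\fp$. The module $\EE_S(S/\fP)$ is injective over $R$ and contains $R/\fp$. Hence it has $\EE_R(R/\fp)$ as a direct summand, and the Claim finishes the proof.
\end{proof}

\begin{theorem}\label{thm:noetherian}
Let $\Lambda$ be a module-finite algebra over a commutative noetherian ring $R$. Let $P$ be a complex of projective $\Lambda$-modules such that $\Hom_\Lambda(P,\Lambda^{(\NN)})$ is acyclic. Then $I\otimes_\Lambda P$ is acyclic for every injective right $\Lambda$-module $I$. In particular, every Gorenstein projective $\Lambda$-module is Gorenstein flat.
\end{theorem}

\begin{proof}
Embed $I$ in an injective $R$-module $J$. Then $J$ is a direct sum of modules $\EE_R(R/\fp)$, so $T(J)$ is acyclic by Proposition \ref{prop:allprimes}. The map $I\to\Hom_R(\Lambda,J)$ sending $y$ to $\lambda\mapsto y\lambda$ is a monomorphism of right $\Lambda$-modules, and it splits because $I$ is injective. So $I\otimes_\Lambda P$ is a direct summand of $T(J)$. The last assertion is the case in which $P$ is totally acyclic.
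\end{proof}

\begin{corollary}\label{cor:consequences}
Let $R$ be a commutative noetherian ring.
\begin{enumerate}
\item Every $R$-module $M$ has a special Gorenstein projective precover. That is, there is an exact sequence $0\to N\to G\to M\to0$ with $G$ Gorenstein projective and $\Ext^1_R(G',N)=0$ for all Gorenstein projective $G'$.
\item If $G$ is Gorenstein projective over $R$ and $R'$ is a commutative flat $R$-algebra, then $R'\otimes_RG$ is Gorenstein projective over $R'$. In particular, $G_\fp$ is Gorenstein projective over $R_\fp$ for every prime $\fp$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:noetherian} and Remark \ref{rem:facts}(3), the Gorenstein projective $R$-modules are exactly the members of $\mathcal{PGF}$. Thus (1) follows from the completeness of the cotorsion pair.

For (2), let $P$ be a totally acyclic complex with $G=\coker(P^{-1}\to P^0)$. Then $R'\otimes_RP$ is an acyclic complex of projective $R'$-modules. An injective $R'$-module $I$ is injective over $R$, so $I\otimes_{R'}(R'\otimes_RP)=I\otimes_RP$ is acyclic. Now apply Remark \ref{rem:facts}(3) over $R'$.
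\end{proof}

\begin{remark}
Theorem \ref{thm:noetherian} would be false with $\Lambda$ in place of $\Lambda^{(\NN)}$. For $A=k[[t]]$ one has $\Ext^j_A(k((t)),A)=0$ for all $j$, because $A$ is complete. Over $R=Q\otimes_kA$, Proposition \ref{prop:tensor} then gives an acyclic complex $P$ of free modules such that $\Hom_R(P,R)$ is acyclic and $J\otimes_RP$ is not.

Our methods do not decide the question for noncommutative noetherian rings that are not module-finite over a commutative noetherian ring.
\end{remark}

\end{document}
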